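# Enhancements of triangulated categories of bounded type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Muro proved an existence criterion and a uniqueness theorem for dg enhancements of triangulated categories with finitely many indecomposables over a perfect field. Jasso and Muro extended this to $d\mathbb Z$-cluster tilting objects. We strengthen both results in three ways. We allow infinitely many indecomposables, assuming only that, for each $X$, the dimension of $\operatorname{Hom}(X,Y)$ is bounded as $Y$ runs over the indecomposables. We characterise the functors, not necessarily equivalences, that lift to the enhancements. Finally, we give a version valid over every field.

## 1. Introduction

Fix a field $k$, an algebraic closure $\bar k$, and an integer $d\ge1$. Categories and functors are $k$-linear, and complexes are graded homologically. A *Krull–Schmidt category* means an essentially small, Hom-finite, idempotent complete additive category. A *quasi-functor* is a morphism in the localisation of the category of dg categories at the quasi-equivalences.

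A subcategory $\mathcal C=\operatorname{add}\mathcal C$ of a Krull–Schmidt triangulated category $T$ is *$d\mathbb Z$-cluster tilting* if
$$\mathcal C[d]=\mathcal C,\qquad T(\mathcal C,\mathcal C[i])=0\ \ (0<i<d),\qquad T=\mathcal C*\mathcal C[1]*\cdots*\mathcal C[d-1].$$
This is equivalent to the usual definition; see [IY, Theorem 3.1]. For $d=1$ it says that $\mathcal C=T$.

Let $\mathcal C$ be a Krull–Schmidt category with an autoequivalence $\Sigma$. A *realisation* of $(\mathcal C,\Sigma)$ consists of a pretriangulated dg category $\mathcal T$ with $H_0\mathcal T$ Krull–Schmidt, and a fully faithful functor $j\colon\mathcal C\to H_0\mathcal T$. We require that the essential image of $j$ is $d\mathbb Z$-cluster tilting and that $j\Sigma\cong[d]j$. Two realisations are *equivalent* if there is an invertible quasi-functor $\Phi\colon\mathcal T\to\mathcal T'$ with $H_0(\Phi)j\cong j'$. For $d=1$, a realisation is an enhanced triangulated structure on $(\mathcal C,\Sigma)$ in the sense of the introduction of [Mu].

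Let $I$ be the bimodule $I(X,Y)=\mathcal C(X,\Sigma^{-1}Y)$.

### Known results

Suppose that $k$ is perfect and that $\mathcal C=\operatorname{proj}\Lambda$ for a finite-dimensional algebra $\Lambda$. Then a realisation exists if and only if $\Lambda$ is self-injective and $\Omega^{d+2}_{\Lambda^e}\Lambda$ is stably isomorphic to $I$. In that case $\mathcal T$ is unique up to quasi-equivalence. This is the main theorem of Muro [Mu] for $d=1$, and of Jasso–Muro [JM, Theorem A] for all $d$. To my knowledge it is the strongest existing result of this kind.

For arbitrary cluster tilting subcategories, Tomonaga [To] and Hanihara [Ha] reconstruct $\mathcal T$ from the *connective dg category* spanned by $\mathcal C$. Their input is thus an enhancement of $\mathcal C$, whereas ours is the ordinary category. The uniqueness theorems of [LO, CNS] concern derived and geometric categories.

### New results

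Call $\mathcal C$ **bounded** if, for every object $X$,
$$\sup\{\dim_k\mathcal C(X,Y): Y\text{ indecomposable}\}<\infty .$$
The bound may depend on $X$. Consider the following condition.

**(P)** There is an exact sequence of $\mathcal C$-bimodules
$$0\to I\to F_{d+1}\to\cdots\to F_0\to\mathcal C\to0$$
in which all the $F_i$ are flat bimodules.

**Theorem A.** *Let $k$ be perfect and let $\mathcal C$ be bounded.*

1. *$(\mathcal C,\Sigma)$ has a realisation if and only if (P) holds.*
2. *Any two realisations of $(\mathcal C,\Sigma)$ are equivalent.*
3. *Suppose that no module $\mathcal C(X,-)$ is simple. If $(\mathcal C,\Sigma)$ and $(\mathcal C,\Sigma')$ both have realisations, then $\Sigma\cong\Sigma'$.*
4. *Let $(\mathcal T,j)$ realise $(\mathcal C,\Sigma)$. Let $(\mathcal T',j')$ realise any pair $(\mathcal C',\Sigma')$, with $\mathcal C'$ not necessarily bounded. For a functor $G\colon\mathcal C\to\mathcal C'$, there is a quasi-functor $\Phi\colon\mathcal T\to\mathcal T'$ with $H_0(\Phi)j\cong j'G$ if and only if $G\Sigma\cong\Sigma'G$ and $G$ preserves weak kernels.*

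For $\mathcal C=\operatorname{proj}\Lambda$, flat bimodules are projective, and (P) forces $\Lambda$ to be self-injective (see the proof of Lemma 2.2). So (P) is then the condition of [Mu, JM], and parts (1) and (2) contain the theorem quoted above. Part (4) appears to be new even in that case.

Over every imperfect field, (1) and (2) fail already for finite $\mathcal C$ (Section 8). The following notion repairs this. A realisation is **absolute** if, for every field extension $K/k$, the additive closure of the image of $\mathcal C$ is $d\mathbb Z$-cluster tilting in $\operatorname{per}(\mathcal T\otimes K)$. Call a realisation *admissible* if it is absolute or if $k$ is perfect.

**Theorem B.** *Let $k$ be any field and $\mathcal C$ any Krull–Schmidt category.*

1. *If (P) holds, then $(\mathcal C,\Sigma)$ has an absolute realisation.*
2. *If $\mathcal C$ is bounded and $(\mathcal C,\Sigma)$ has an admissible realisation, then (P) holds.*
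3. *If $(\mathcal C,\Sigma)$ satisfies (P), then parts (2)–(4) of Theorem A hold for admissible realisations.*

Theorem A is a special case of Theorem B. In the next statement, "algebraic" means "having a $k$-linear dg enhancement".

**Corollary C.** *Let $k$ be perfect and let $T,T'$ be algebraic Krull–Schmidt triangulated categories.*

1. *If $T$ is bounded, or has a bounded $d\mathbb Z$-cluster tilting subcategory, then $T$ has a unique dg enhancement.*
2. *If $T$ is bounded, every linear equivalence $G\colon T\to T'$ with $G[1]\cong[1]G$ underlies a triangle equivalence. The condition on the shift is automatic if no $T(X,-)$ is simple.*
3. *If $T$ is bounded, every exact functor $T\to T'$ is isomorphic, as a linear functor, to one induced by a quasi-functor between any given enhancements.*

Bounded categories include:

* all locally finite triangulated categories;
* the Hom bounded categories of [BPP], among them the discrete cluster categories [IT] and their completions [PY];
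* bounded derived categories of tubes, and cluster tubes, where the bound depends on $X$.

For $d>1$ only $\mathcal C$ has to be bounded, and $T$ may be wild.

### Method

The proofs do not use [Mu], [JM] or their spectral sequence. We work with the connective cover $A$ of the dg category spanned by $\mathcal C$, and attach to it a bimodule $F(A)$. If $F(A)$ is flat, the obstructions to constructing $A$ and to constructing functors out of $A$ all vanish (Sections 4 and 5). A dévissage theorem, Proposition 2.3, shows that boundedness forces flatness. It replaces the theorem of Auslander and Reiten [AR] used in the finite case.

The inductive construction in Section 4 is in the spirit of [BDG]. Section 6 follows Amiot [Am] and Guo [Gu], and is close to results of [To, Ha]. We include its proofs for completeness.

## 2. Modules over categories

Let $\Lambda$ be a small Hom-finite category, not necessarily additive. Left modules are covariant and right modules are contravariant. A module is *free* if it is a sum of representables, and *pfd* if all its values are finite-dimensional. A subscript $K$ denotes extension of scalars to a field $K$.

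For an automorphism $\Sigma$ of $\Lambda$, define $I$ and (P) as above. For a right module $M$ and a left module $N$ we have $M\otimes_\Lambda I=M\Sigma$ and $I\otimes_\Lambda N=N\Sigma^{-1}$.

**Lemma 2.1.** *Over any small category, $\operatorname{Ext}^i(F,E)=0$ for $i>0$ if $F$ is flat and $E$ is pfd.*

*Proof.* Let $D=\operatorname{Hom}_k(-,k)$. Then $E=DDE$, and $\operatorname{Ext}^i(F,DDE)=D\operatorname{Tor}_i(F,DE)=0$. ∎

**Lemma 2.2** (compare [Co]). *If (P) holds, finitely presented right $\Lambda$-modules are closed under kernels.*

*Proof.* All terms of (P) are flat on each side, so (P) stays exact after applying $M\otimes_\Lambda-$. Moreover, $M\otimes_\Lambda F_{d+1}$ is flat, since $F_{d+1}$ is a filtered colimit of free bimodules. Hence every right module embeds in a flat one. A map from a finitely presented module to a flat one factors through a finitely generated free module. So every finitely presented right module embeds in a finitely generated free one. The same holds for left modules.

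Let $f\colon P_1\to P_0$ be a map of finitely generated free right modules. It suffices to show that $\ker f$ is finitely generated. Write $(-)^*$ for the duality between finitely generated free right and left modules. Embedding $\operatorname{coker}f^*$ gives a map $g\colon P\to P_1$ with $\ker g^*=\operatorname{im}f^*$. Embedding $\operatorname{coker}g$ gives $h\colon P_1\to P'$ with $\ker h=\operatorname{im}g$. Since $g^*h^*=0$, the map $h^*$ factors through $f^*$, so $h$ factors through $f$. Therefore $\ker f\subseteq\ker h=\operatorname{im}g\subseteq\ker f$. ∎

For left modules $P$ over $\Lambda$ and $N$ over a small category $\Gamma$, put $(P\boxtimes N)(Y,Y')=P(Y)\otimes N(Y')$.

**Proposition 2.3 (dévissage).** *Let $k$ be algebraically closed, and suppose that $\sup_Y\dim\Lambda(X,Y)<\infty$ for every $X$. Let $\mathcal W$ be a class of left $\Lambda\otimes\Gamma$-modules that contains every $P\boxtimes N$ and is closed under extensions and filtered colimits. Then $\mathcal W$ contains all modules.*

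*Proof.* Put $b(P)=\sup_Y\dim P(Y)$.

**Claim.** *If $0<b(P)<\infty$ and $W\subseteq P\boxtimes N$ is a finitely generated submodule, there are submodules $0\ne P'\subseteq P$ and $N'\subseteq N$ with $W\cap(P'\boxtimes N)=P'\boxtimes N'$.*

Choose a nonzero submodule $H\subseteq P$ with $b(H)$ minimal. For $0\neq v\in H(Y)$, define a submodule of $N$ by
$$N_v=\{n: v\otimes n\in W\}.$$
If $f\colon Y\to Z$ and $fv\ne0$, then $N_v\subseteq N_{fv}$.

*Step 1: there is a $v$ such that $N_{fv}=N_v$ whenever $fv\neq0$.*

Otherwise there are morphisms $Y_1\to Y_2\to\cdots$ and compatible nonzero elements $v_i\in H(Y_i)$ for which the $N_{v_i}$ increase strictly. The space $P_\infty=\operatorname{colim}P(Y_i)$ is finite-dimensional. Let $v_\infty\in P_\infty$ be the image of the $v_i$, and put
$$W_\infty=\operatorname{colim}W(Y_i,-)\subseteq P_\infty\otimes N.$$
The module $W$ is a quotient of a finite sum of modules $\Lambda(X,-)\boxtimes\Gamma(X',-)$, and each $\operatorname{colim}_i\Lambda(X,Y_i)$ is finite-dimensional. So $W_\infty$ is a finitely generated $\Gamma$-module.

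For large $m$, choose a linear section of $P(Y_m)\to P_\infty$. It induces maps $s_i\colon P_\infty\to P(Y_i)$ for $i\ge m$. For large $i$ we have $s_iv_\infty=v_i$, and $s_i\otimes1$ sends the finitely many generators of $W_\infty$ into $W(Y_i,-)$. Thus $(s_i\otimes1)W_\infty\subseteq W(Y_i,-)$. If $n\in N_{v_{i+1}}$, then $v_\infty\otimes n\in W_\infty$, and so $v_i\otimes n\in W$. This gives $N_{v_{i+1}}=N_{v_i}$, a contradiction.

*Step 2.* Take $v$ as in Step 1. Let $P'$ be the submodule generated by $v$, and let $N'=N_v$. Then $P'\boxtimes N'\subseteq W$. Every element of $P'$ has the form $fv$. Therefore the image $W'$ of $W\cap(P'\boxtimes N)$ in $P'\boxtimes(N/N')$ contains no nonzero pure tensor. We show that $W'=0$.

If not, choose a nonzero element $\sum_{i=1}^r u_i\otimes n_i$ of $W'$ with $r$ minimal over all pairs of objects. Then $r\ge2$, and the $n_i$ are linearly independent. By minimality, for each morphism $f$ the elements $fu_1,\dots,fu_r$ are either all zero or linearly independent. Let $U\subseteq H$ be the submodule generated by $u_1$. For each $Z$, the rule $fu_1\mapsto fu_2$ is then a well-defined linear map $U(Z)\to H(Z)$ with no eigenvector. But $b(U)=b(H)$, so $U(Z)=H(Z)\ne0$ for some $Z$. This is impossible over an algebraically closed field. The Claim follows.

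Now let $E=(P\boxtimes N)/W$ with $b(P)<\infty$ and $W$ finitely generated. By Zorn's lemma, choose $P_0\subseteq P$ maximal such that the image $E_0$ of $P_0\boxtimes N$ in $E$ belongs to $\mathcal W$. If $P_0\ne P$, apply the Claim to $P/P_0$ and the image of $W$. We obtain $P_1\supsetneq P_0$ such that the image of $P_1\boxtimes N$ in $E$ is an extension of $(P_1/P_0)\boxtimes(N/N')$ by $E_0$. This contradicts maximality. Hence $E\in\mathcal W$.

Cyclic modules are filtered colimits of such modules $E$, with $P$ and $N$ representable. Finitely generated modules are iterated extensions of cyclic ones, and every module is a filtered union of finitely generated ones. ∎

**Lemma 2.4.** *Let $k$ be algebraically closed and $\mathcal C'$ Krull–Schmidt. Let $R,R'\colon\Lambda\to\mathcal C'$ be functors, and suppose that $NR$ is flat for every left $\mathcal C'$-module $N$. Then*
$$\operatorname{Ext}^n_{\Lambda^e}(\Lambda,\mathcal C'(R-,R'-))=0\qquad(n>0).$$

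*Proof.* Let $Z$ run over the indecomposables of $\mathcal C'$ up to isomorphism. Let $S_Z$ be the simple quotient of $\mathcal C'(Z,-)$, and put $H_Z=S_ZR$. The surjection $\mathcal C'(Z,R-)\to H_Z$ splits by Lemma 2.1. The splittings define a natural map
$$\textstyle\bigoplus_Z H_Z(X)\otimes Z\longrightarrow RX.$$
The sum is finite, since $\dim H_Z(X)$ is the multiplicity of $Z$ in $RX$. The map becomes bijective after applying any $S_Z$, so it is an isomorphism. The coefficient bimodule is therefore $\prod_Z\operatorname{Hom}_k(H_Z,\mathcal C'(Z,R'-))$. The group in question is then $\prod_Z\operatorname{Ext}^n_\Lambda(H_Z,\mathcal C'(Z,R'-))$, which vanishes by Lemma 2.1. ∎

## 3. The bimodule $F(A)$

A dg category is *connective* if its morphism complexes are concentrated in degrees $\ge0$. It is *semi-free* if it is connective and its underlying graded category is free on a graded quiver $V$. Every connective dg category has a semi-free resolution with the same objects, obtained by adjoining generators degree by degree.

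Over a connective dg category, a bounded below dg module that is projective as a graded module is h-projective. To see this, filter it by the submodules generated in degrees $\le n$.

Let $A$ be semi-free, and put
$$\Lambda=H_0A,\qquad \mathfrak a=\ker(A\to\Lambda),\qquad Q=\mathfrak a/\mathfrak a^2 .$$
Then $Q$ is a complex of $\Lambda$-bimodules. For $i\ge1$, the bimodule $Q_i=\Lambda V_i\Lambda$ is free on $V_i$. We write $\bar a\in Q_i$ for the image of $a\in A_i$.

We recall some standard facts (compare [CQ]). Put $(A\otimes A)(X,Y)=\bigoplus_ZA(Z,Y)\otimes A(X,Z)$. The kernel $\Omega$ of the composition map $A\otimes A\to A$ is free, as a graded bimodule, on the elements $v\otimes1-1\otimes v$ with $v\in V$. Hence
$$L=\Lambda\otimes_A\operatorname{cone}(\Omega\to A\otimes A)\otimes_A\Lambda$$
is a complex of free $\Lambda$-bimodules, with $L_0=\Lambda\otimes\Lambda$ and $L_{i+1}=\Lambda V_i\Lambda$. For right and left $\Lambda$-modules $M$ and $N$,
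$$M\otimes_\Lambda L\otimes_\Lambda N\simeq M\otimes^{\mathbf L}_AN. \tag{1}$$

The sequence $0\to\Lambda\otimes_A\Omega\to\Lambda\otimes A\to\Lambda\to0$ is a free resolution of each graded right $A$-module $\Lambda(-,Y)$. By Schanuel's lemma, $\mathfrak a(-,Y)$ is graded projective. So $Q(-,Y)=\mathfrak a(-,Y)\otimes_A^{\mathbf L}\Lambda$. Computing the graded $\operatorname{Tor}_1(\Lambda,\Lambda)$ with the same resolution gives an exact sequence of complexes
$$0\to Q\to\Lambda\otimes_A\Omega\otimes_A\Lambda\to\Lambda\otimes\Lambda\to\Lambda\to0,$$
whose first map is induced by $a\mapsto a\otimes1-1\otimes a$. Thus
$$H_0L=\Lambda,\qquad H_{i+1}L=H_iQ\ \ (i\ge0),\qquad L_{i+1}=Q_i\ \ (i\geq 1).$$
All these constructions are natural for dg functors.

**Lemma 3.1.** *If $U\in D(A)$ has $H_iU=0$ for $i<n$, then $H_iU\to H_i(U\otimes_A^{\mathbf L}\Lambda)$ is bijective for $i\le n$.*

*Proof.* The fibre is $U\otimes^{\mathbf L}_A\mathfrak a$. Its homology lies in degrees $\geq n+1$, because that of $\mathfrak a$ lies in degrees $\ge1$. ∎

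Let $\Lambda$ be Hom-finite with an automorphism $\Sigma$, and let $d\le m\le\infty$. A connective dg category $A$ is **$m$-polynomial of type $(\Lambda,\Sigma)$** if:

* $H_0A=\Lambda$, and $H_iA=0$ for $0<i<d$ and for $i>m$;
* it is equipped with classes $\iota_Y\in H_dA(Y,\Sigma Y)$ satisfying $(\Sigma g)\iota_X=\iota_Yg$ for all $g\in\Lambda(X,Y)$;
* left multiplication $\iota_Y\colon H_iA(X,Y)\to H_{i+d}A(X,\Sigma Y)$ is bijective for $0\le i\le m-d$.

Then every $H_iA$ is pfd, and $g\mapsto\iota g$ identifies $I$ with $H_dA$. We also write $\iota_Y$ for a chosen representing cycle.

*Polynomial* means $\infty$-polynomial. In that case every class of degree $nd\geq0$ is uniquely of the form $\iota^ng$. So right multiplication by $\iota$ is also bijective in degrees $\ge0$.

**Lemma 3.2.** *Let $A$ be semi-free and $m$-polynomial. Then $H_dA\cong H_dQ$, and $H_iQ=0$ for all $i\le m+1$ with $i\ne d$. If $m<\infty$, there is a bijection*
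$$\beta\colon H_{m+1-d}A(X,Y)\to H_{m+2}Q(X,\Sigma Y),\qquad [x]\mapsto[\bar y],\quad\text{where }\partial y=\iota_Yx.$$

*Proof.* Let $C$ be the cone of $\iota_Y\colon A(-,Y)[d]\to\mathfrak a(-,\Sigma Y)$. It is h-projective. The long exact sequence gives $H_iC=0$ for $i\le m+1$. For finite $m$ it also gives $H_{m+2}C\cong H_{m+1-d}A(-,Y)$, where $[x]$ corresponds to the class of the cycle $(y,\pm x)$.

Now $C\otimes_A\Lambda$ is the cone of $\Lambda(-,Y)[d]\to Q(-,\Sigma Y)$. The cycle $(y,\pm x)$ maps to $(\bar y,0)$, because $x$ has positive degree. All assertions follow from Lemma 3.1 applied to $C$. ∎

For such an $A$, define
$$F(A)=\operatorname{coker}(\partial\colon Q_{d+1}\to Q_d).$$
Lemma 3.2 gives an exact sequence of bimodules
$$0\to I\to F(A)\to L_d\to\cdots\to L_0\to\Lambda\to0. \tag{2}$$
If $A$ is polynomial, then $\cdots\to Q_{d+1}\to Q_d$ is a free resolution of $F(A)$. So, by (1),
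$$\operatorname{Tor}_i^{\Lambda^e}(F(A),N\boxtimes M)=H_{i+d+1}(M\otimes^{\mathbf L}_AN)\qquad(i\ge1). \tag{3}$$

Call $A$ **regular** if $H_i(M\otimes_A^{\mathbf L}N)=0$ for all $i>d+1$ and all $\Lambda$-modules $M,N$. We have $F(A_K)=F(A)_K$. Hence, if $A$ is polynomial and $F(A)$ is flat, every $A_K$ is regular by (3).

**Proposition 3.3.** *Let $A$ be semi-free and polynomial.*

1. *If $A_{\bar k}$ is regular, so is $A$. The converse holds if $k$ is perfect.*
2. *If $A_{\bar k}$ is regular and $\Lambda$ is a bounded Krull–Schmidt category, then $F(A)$ is flat.*

*Proof.* (1) The first assertion follows by extending scalars in $M$ and $N$. For the converse, let $M,N$ be $\Lambda_{\bar k}$-modules and put $S=\bar k\otimes_k\bar k$. Then
$$M\otimes_{\Lambda_{\bar k}}L_{\bar k}\otimes_{\Lambda_{\bar k}}N=(M\otimes_\Lambda L\otimes_\Lambda N)\otimes_S\bar k .$$
If $k$ is perfect, $S$ is a filtered union of finite products of fields. So $S$ is von Neumann regular, and $-\otimes_S\bar k$ is exact.

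(2) Let $\Lambda_0\subset\Lambda$ be the full subcategory of indecomposables. The category $(\Lambda_0)_{\bar k}$ has the same modules and bimodules as $\Lambda_{\bar k}$, and it satisfies the hypothesis of Proposition 2.3. Consider the class of bimodules $E$ with $\operatorname{Tor}_1(F(A)_{\bar k},E)=0$. It is closed under extensions and filtered colimits, and it contains every $N\boxtimes M$ by (3). So it contains all bimodules. Thus $F(A)_{\bar k}$ is flat, and $F(A)$ is flat by faithfully flat descent. ∎

## 4. Existence

**Proposition 4.1.** *If $(\Lambda,\Sigma)$ satisfies (P), there is a semi-free polynomial dg category $A$ of type $(\Lambda,\Sigma)$ with $F(A)$ flat.*

*Proof.* **First stage.** Choose a semi-free $A$ with generators in degrees $\le d$, such that $H_0A=\Lambda$ and $H_iA=0$ for $0<i<d$. By Lemma 3.1 applied to $\mathfrak a$, there is an exact sequence
$$0\to Z\to L_{d+1}\to\cdots\to L_0\to\Lambda\to0,\qquad Z=H_dQ\cong H_dA.$$
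Lift the identity of $\Lambda$ to a chain map from $L$ to the complex $F_\bullet$ of (P). It induces a map $g\colon Z\to I$.

Adjoining generators of degree $d$ with zero differential adds the same free summand to $Z$ and to $L_{d+1}$. We may map this summand onto $I\subseteq F_{d+1}$, and so assume that $g$ is surjective.

Now adjoin generators of degree $d+1$ whose boundaries represent the elements of $\ker g\subseteq H_dA$. The image of $Q_{d+1}\to Q_d$ becomes $\ker g$. By Lemma 3.1, the new category has $H_dA\cong H_dQ\cong I$ as bimodules. Let $\iota_Y$ correspond to $1_Y\in I(Y,\Sigma Y)$. Finally, kill all homology above degree $d$ using generators of degrees $\ge d+2$.

The result $A^{(d)}$ is $d$-polynomial, with $F:=F(A^{(d)})=L_{d+1}/\ker g$. Our chain map induces a quasi-isomorphism from $F\to L_d\to\cdots\to L_0$ to $F_\bullet$. Its cone is an exact sequence
$$0\to F\to L_d\oplus F_{d+1}\to\cdots\to L_0\oplus F_1\to F_0\to0.$$
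Kernels of surjections between flat modules are flat, so $F$ is flat.

**Inductive step.** Let $A=A^{(m)}$ be semi-free and $m$-polynomial, with $F(A)=F$. By Lemma 3.2, the sequence $Q_{m+2}\to\cdots\to Q_d\to F\to0$ is exact. Hence $\partial Q_{m+2}$ is flat. By the same lemma, $E=H_{m+2}Q$ is pfd. By Lemma 2.1, the sequence
$$0\to E\to Q_{m+2}/\partial Q_{m+3}\to\partial Q_{m+2}\to0$$
splits. So there is a bimodule map $\theta\colon Q_{m+2}\to E$ that sends every cycle to its homology class.

Let $A'=A\oplus E[m+1]$ be the trivial square-zero extension of graded categories, where $A$ acts on $E$ through $\Lambda$. Give it the differential $\partial'$ that vanishes on $E$, equals $\partial$ on $A_i$ for $i\ne m+2$, and satisfies
$$\partial'a=\partial a+\theta(\bar a)\qquad(a\in A_{m+2}).$$
The Leibniz rule holds because $a\mapsto\theta(\bar a)$ is an $A_0$-bimodule map vanishing on $\mathfrak a^2$. Also $\partial'^2=0$, because $\theta\partial=0$.

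Since $H_iA=0$ for $i>m$, we have $H_{m+1}A'=E$ and $H_iA'=H_iA$ for $i\ne m+1$. Let $x\in A_{m+1-d}$ be a cycle and write $\iota x=\partial y$. Then $\partial'y=\iota x+\theta(\bar y)$, so in $H_{m+1}A'$ we have
$$\iota[x]=-\theta(\bar y)=-\beta[x].$$
As $\beta$ is bijective, $A'$ is $(m+1)$-polynomial.

The map $a\mapsto\theta(\bar a)$ vanishes on the subcategory of $A$ generated by $V_{\le m+1}$. So this subcategory is also a dg subcategory of $A'$, and its inclusion is bijective on $H_i$ for $i\le m$. Extend it to a semi-free resolution $A^{(m+1)}\to A'$, by adjoining generators of degree $m+1$ with zero differential and generators of higher degrees. This does not change $\operatorname{coker}(Q_{d+1}\to Q_d)$, so $F(A^{(m+1)})=F$.

Finally, $A^{(m+1)}$ and $A^{(m)}$ agree in degrees $\le m$. The sequence therefore stabilises in each degree to a semi-free polynomial $A$ with $F(A)=F$. ∎

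## 5. Lifting functors

In this section $A$ and $A'$ are semi-free and polynomial, of types $(\mathcal C,\Sigma)$ and $(\mathcal C',\Sigma')$, where $\mathcal C$ and $\mathcal C'$ are Krull–Schmidt. We assume that $F=F(A)$ is flat. Primes denote objects attached to $A'$.

Let $G\colon\mathcal C\to\mathcal C'$ be a functor. A *lift* of $G$ is a dg functor $f\colon A\to A'$ with $H_0f=G$.

**Lemma 5.1.** *Every $G$ has a lift $f$. If a bimodule map $\chi\colon I\to I'(G-,G-)$ extends along $I\subseteq F$, then there is also a lift $f'$ with $H_df'=H_df+\chi$.*

*Proof.* Define $f$ on $V_0$ by choosing representatives. For $v\in V_1$ the element $f(\partial v)$ is a boundary, so $f$ extends to $V_1$.

Suppose that $f$ is defined on the subcategory generated by $V_{\le m}$, with $m\ge1$. Put $E_m=H_mA'(G-,G-)$. The map $A_{m+1}\to E_m$, $a\mapsto[f(\partial a)]$, is a map of $A_0$-bimodules and vanishes on words in $V_{\le m}$. So it induces a map $c\colon Q_{m+1}\to E_m$, and $c\partial=0$. The functor $f$ extends to $V_{m+1}$ exactly when $c=0$.

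Given a bimodule map $b\colon Q_m\to E_m$, we may add to each $f(v)$, $v\in V_m$, a cycle representing $b(\bar v)$. For every $a\in A_m$ this changes $f(a)$ by a cycle representing $b(\bar a)$. Hence it replaces $c$ by $c+b\partial$.

If $m<d$, then $E_m=0$. If $m\ge d$, the class of $c$ lies in $\operatorname{Ext}^{m+1-d}(F,E_m)$, which vanishes by Lemma 2.1. So we can always arrange that $c=0$. Each generator is corrected at most once, so the process defines a lift.

For the last assertion, restrict a lift $f$ to the subcategory generated by $V_{\le d}$; there $c=0$. Correct it by the map $b\colon Q_d\to F\to E_d$ given by an extension of $\chi$. Since $b\partial=0$, we still have $c=0$. The construction then continues without further changes on $V_{\le d}$, and the resulting lift has $H_df'=H_df+\chi$. ∎

By Yoneda's lemma, bimodule maps $I\to I'(G-,G-)$ correspond to natural transformations $\varphi\colon G\Sigma^{-1}\to\Sigma'^{-1}G$, through the formula $g\mapsto\varphi_Y\circ Gg$. Let $\varphi_f$ correspond to $H_df$. In homology,
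$$f(\iota_{\Sigma^{-1}Y})=\iota'_{\Sigma'^{-1}GY}\circ(\varphi_f)_Y. \tag{4}$$

**Proposition 5.2.** *Suppose that $A'_{\bar k}$ is regular and that every module $\mathcal C'(Z,G-)$ is flat. Assume one of the following:*

* (a) *$G\Sigma\cong\Sigma'G$;*
* (b) *$\mathcal C'=\mathcal C$, $G$ is the identity, and no $\mathcal C(X,-)$ is simple.*

*Then $G$ has a lift $f$ with $\varphi_f$ invertible.*

*Proof.* Choose any lift $f$ and put $\varphi=\varphi_f$.

**Claim.** *For every right $\mathcal C$-module $M$ and left $\mathcal C'$-module $N$, the map*
$$\operatorname{Tor}_1^{\mathcal C}(M,NG\Sigma^{-1})\to\operatorname{Tor}^{\mathcal C}_1(M,N\Sigma'^{-1}G)$$
*induced by $N\varphi$ is injective. The same holds for all modules over $\mathcal C_{\bar k}$ and $\mathcal C'_{\bar k}$.*

The proof is the same over both fields, since $A$ and $A'$ are regular over both. The functor $f$ induces a chain map
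$$u\colon L\otimes_{\mathcal C}NG\longrightarrow(L'\otimes_{\mathcal C'}N)G$$
between bounded below complexes of flat left $\mathcal C$-modules. The complexes $L$ and $L'$, and their homologies, are projective on each side. So the source and target of $u$ have homology only in degrees $0$ and $d+1$. On $H_0$ the map $u$ is the identity of $NG$, and on $H_{d+1}$ it is $N\varphi$. Hence
$$\operatorname{cone}(u)\simeq\operatorname{cone}(N\varphi)[d+1].$$

Apply $M\otimes_{\mathcal C}-$. By (1), the source of $u$ becomes $M\otimes^{\mathbf L}_ANG$. The target becomes $G_!M\otimes^{\mathbf L}_{A'}N$, where $G_!M$ is the induced $\mathcal C'$-module. By regularity, neither has homology above degree $d+1$. So $H_{d+3}(M\otimes_{\mathcal C}\operatorname{cone}u)=0$. This says that $H_2(M\otimes^{\mathbf L}_{\mathcal C}\operatorname{cone}N\varphi)=0$, which proves the Claim.

**Case (a).** Put $R=G\Sigma^{-1}$. Use a fixed isomorphism $\Sigma'^{-1}G\cong R$ to regard $\varphi$ as an endomorphism of $R$. Fitting's lemma gives a decomposition of functors $R=R_0\oplus R_1$, where $\varphi$ is nilpotent on each $R_0X$ and invertible on $R_1$. Let $e$ be the projection onto $R_0$. Then $\varphi+e$ is invertible. By Lemma 5.1, it suffices to show that the bimodule map $\chi$ corresponding to $e$ extends to $F$.

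Since $G=R\Sigma$ and $e$ is natural, $\chi$ takes values in the direct summand
$$E(X,Y)=\mathcal C'(R_0\Sigma X,R_0Y)$$
of $I'(GX,GY)\cong\mathcal C'(R\Sigma X,RY)$. By (2), the obstruction to extending $\chi\colon I\to E$ lies in
$$\operatorname{Ext}^1_{\mathcal C^e}(F/I,E)=\operatorname{Ext}^{d+2}_{\mathcal C^e}(\mathcal C,E).$$

Extend scalars to $\bar k$. By the Claim, $\varphi$ acts injectively on every $\operatorname{Tor}_1(M,NR_0)$. It also acts locally nilpotently, because each class is represented by a finite sum involving finitely many objects. So these groups vanish, and every $NR_0$ is flat. The same is then true of every $NR_0\Sigma$.

Apply Lemma 2.4 to $R_0\Sigma$ and $R_0$, with target the idempotent completion of $\mathcal C'_{\bar k}$. It gives
$$\operatorname{Ext}^{d+2}_{\mathcal C^e}(\mathcal C,E_{\bar k})=\operatorname{Ext}^{d+2}_{\mathcal C_{\bar k}^e}(\mathcal C_{\bar k},E_{\bar k})=0.$$
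As a $\mathcal C$-bimodule, $E$ is a direct summand of $E_{\bar k}$. So the obstruction vanishes.

**Case (b).** Suppose that $\varphi_X$ is not invertible for some indecomposable $X$. Let $N$ be the simple quotient of $\mathcal C(\Sigma^{-1}X,-)$. Then $N\varphi=0$, because $\varphi_X$ lies in the radical and $N\Sigma^{-1}$ vanishes on the indecomposables not isomorphic to $X$. By the Claim, $N\Sigma^{-1}$ is flat. It is the simple quotient of $\mathcal C(X,-)$, and the quotient map splits by Lemma 2.1. So the indecomposable module $\mathcal C(X,-)$ is simple, a contradiction. ∎

## 6. Inverting $\iota$

Again $\Lambda$ is any small Hom-finite category with an automorphism $\Sigma$. A dg category $B$ is **Laurent of type $(\Lambda,\Sigma)$** if $H_0B=\Lambda$, if $H_iB=0$ for $i\notin d\mathbb Z$, and if it is equipped with natural classes $\iota_Y\in H_dB(Y,\Sigma Y)$ that are invertible in $H_*B$. A **model** of $B$ is a semi-free resolution $A\to\tau_{\ge0}B$. Models are polynomial.

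We use the following standard facts.

* **Dg quotients** [Dr; Ke, §4.4]. The dg quotient of a pretriangulated dg category enhances the Verdier quotient. A quasi-functor that kills the subcategory factors through the dg quotient.
* **Neeman** [Ne, §2]. If $\mathcal S\subseteq\operatorname{per}A$ is thick, every perfect object in the localising subcategory of $D(A)$ generated by $\mathcal S$ belongs to $\mathcal S$.
* **Iyama–Yoshino** [IY, Proposition 2.1]. In a Krull–Schmidt triangulated category, let $\mathcal X,\mathcal Y$ be closed under sums and summands, with $\operatorname{Hom}(\mathcal X,\mathcal Y)=0$. Then $\mathcal X*\mathcal Y$ is closed under summands.

For polynomial $A$, write $\widehat Y=A(-,Y)$. The cone of $\iota_Y\colon\widehat Y[d]\to\widehat{\Sigma Y}$ is $\Lambda(-,\Sigma Y)$. Let $\mathcal S\subseteq\operatorname{per}A$ be the thick subcategory generated by these cones.

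**Proposition 6.1.** *Every semi-free polynomial $A$ is a model of some Laurent dg category. If $A$ is a model of $B$, then:*

1. *$-\otimes^{\mathbf L}_AB$ identifies $\operatorname{per}B$ with the idempotent completion of $(\operatorname{per}A)/\mathcal S$;*
2. *every dg functor $g\colon A\to B'$ that makes the $\iota_Y$ invertible in $H_*B'$ extends to a quasi-functor $\operatorname{per}_{\rm dg}B\to\operatorname{per}_{\rm dg}B'$.*

*Proof.* Fix $Y$ and put $Y_n=\widehat{\Sigma^nY}[-nd]$. The classes $\iota$ give maps $Y_0\to Y_1\to\cdots$ with cones in $\mathcal S$. Consider the cohomological functor $h(U)=\operatorname{colim}_n\operatorname{Hom}(U,Y_n)$ on $\operatorname{per}A$. We have
$$h(\widehat X[i])=\operatorname{colim}_nH_{i+nd}A(X,\Sigma^nY).$$
Right multiplication by $\iota$ is bijective in degrees $\ge0$, so $h$ vanishes on $\mathcal S$.

The natural map $h(U)\to\operatorname{Hom}_{(\operatorname{per}A)/\mathcal S}(U,\widehat Y)$ is bijective. It is injective because a morphism killed in the quotient factors through an object of $\mathcal S$. For surjectivity, consider a fraction $U\to Z\xleftarrow{s}\widehat Y$ with $\operatorname{cone}s\in\mathcal S$. Then $h(s)$ is bijective, so some $\widehat Y\to Y_n$ factors through $s$. Hence the fraction comes from $h(U)$.

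Let $\mathcal D$ be the dg quotient of $\operatorname{per}_{\rm dg}A$ by $\mathcal S$, and put $B_A(X,Y)=\mathcal D(\widehat X,\widehat Y)$. The computation above shows that $B_A$ is Laurent and that $A\to B_A$ is bijective on $H_i$ for $i\geq0$. So $A$ is a model of $B_A$.

For $g$ as in (2), the functor $-\otimes^{\mathbf L}_AB'$ kills $\mathcal S$. It therefore induces a quasi-functor $\mathcal D\to\operatorname{per}_{\rm dg}B'$. Apply this first to the given map $A\to B$. The induced map $H_*B_A\to H_*B$ is bijective in degrees $\ge0$, and hence in all degrees, since $\iota$ is invertible. So $\operatorname{per}_{\rm dg}\mathcal D\simeq\operatorname{per}_{\rm dg}B$. Both (1) and (2) follow. ∎

**Proposition 6.2.** *Let $A$ be a model of $B$, and let $\mathcal C_B\subseteq\operatorname{per}B$ be the additive closure of the representables.*

1. *If $\mathcal C_B$ is $d\mathbb Z$-cluster tilting, then $A$ is regular.*
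2. *If $F(A)$ is flat, then $\mathcal C_B$ is $d\mathbb Z$-cluster tilting.*

*Proof.* For $U\in D(A)$, write $\operatorname{fd}U\le n$ if $H_i(U\otimes^{\mathbf L}_AN)=0$ for all $i>n$ and all left $\Lambda$-modules $N$.

(1) For a dg $B$-module $U$, let $\tau U$ be $\tau_{\ge0}U$, regarded as an $A$-module. A short exact sequence $0\to U\to U'\to U''\to0$ of dg modules gives an exact sequence
$$0\to\tau U\to\tau U'\to\tau U''\to\operatorname{coker}(H_0U'\to H_0U'')\to0. \tag{5}$$

We claim that $\operatorname{fd}\tau Z\le r$ if $Z\in\mathcal C_B*\cdots*\mathcal C_B[r]$ and $0\le r<d$. For $r=0$ this holds because $\tau B(-,Y)\simeq\widehat Y$. For $r>0$, take a triangle $Z'\to X\to Z\to Z'[1]$ with $X\in\mathcal C_B$ and $Z'\in\mathcal C_B*\cdots*\mathcal C_B[r-1]$. Then $H_0(Z'[1])=0$, so the last term of (5) vanishes. The claim follows by induction.

A finitely presented $\Lambda$-module $M$ is the cokernel of $H_0X_1\to H_0X_0$ for some map $X_1\to X_0$ in $\mathcal C_B$. The fibre $Z$ of this map has $\operatorname{fd}\tau Z\le d-1$. So (5) gives $\operatorname{fd}M\le d+1$. Passing to filtered colimits gives the same bound for all $M$.

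(2) By (2) and Lemma 2.2, the finitely presented $\Lambda$-modules form an abelian subcategory closed under extensions. In particular, perfect $A$-modules have finitely presented homology. Let $\mathcal P\subseteq D(A)$ be the additive closure of the $\widehat Y$.

*Suppose that all $H_iU$ are finitely presented, that $H_iU=0$ for $i<a$, and that $\operatorname{fd}U\le b$, where $a\le b$. Then*
$$U\in\mathcal P[a]*\cdots*\mathcal P[b]. \tag{6}$$

If $a=b$, Lemma 3.1 shows that $U\otimes_A^{\mathbf L}\Lambda\simeq(H_aU)[a]$. So $H_aU$ is flat and finitely presented, hence projective. Choose $P\in\mathcal P$ and a map $P[a]\to U$ that is bijective on $H_a$. Its cone is killed by $-\otimes^{\mathbf L}_A\Lambda$, so it is zero by Lemma 3.1. If $a<b$, choose $P[a]\to U$ surjective on $H_a$. Its cone satisfies the hypotheses with $(a+1,b)$ in place of $(a,b)$. This proves (6) by induction.

Since $A$ is regular, (6) shows that every finitely presented $\Lambda$-module is perfect over $A$. Such a module has a resolution by sums of the $\Lambda(-,Y)$. It therefore lies in $\mathcal S$, by Neeman's theorem.

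Let $U\in\operatorname{per}A$, and choose $n\in d\mathbb Z$ with $\operatorname{fd}U\le n$. Then $\tau_{<n}U\in\mathcal S$, and regularity gives $\operatorname{fd}\tau_{<n}U\le n+d$. Hence $\operatorname{fd}\tau_{\ge n}U\le n+d-1$. Since $\mathcal C_B[n]=\mathcal C_B$, (6) gives
$$U\otimes^{\mathbf L}_AB\cong(\tau_{\ge n}U)\otimes^{\mathbf L}_AB\in\mathcal C_B*\cdots*\mathcal C_B[d-1].$$
By Proposition 6.1, every object of $\operatorname{per}B$ is a summand of such an object. The category $\operatorname{per}B$ is Krull–Schmidt, and $\operatorname{Hom}(\mathcal C_B,\mathcal C_B[i])=0$ for $0<i<d$. So $\mathcal C_B*\cdots*\mathcal C_B[d-1]$ is closed under summands, and it equals $\operatorname{per}B$. ∎

## 7. Proofs of the main results

Replace $\mathcal C$ and $\mathcal C'$ by skeleta, so that autoequivalences become automorphisms.

A realisation $(\mathcal T,j)$ gives a Laurent dg category $B(X,Y)=\mathcal T(jX,jY)$. Since $j\mathcal C$ generates the idempotent complete category $H_0\mathcal T$, we have $\mathcal T\simeq\operatorname{per}_{\rm dg}B$. Conversely, if $B$ is Laurent of type $(\mathcal C,\Sigma)$ and $\mathcal C_B$ is $d\mathbb Z$-cluster tilting, then $\operatorname{per}_{\rm dg}B$ is a realisation.

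If $A$ is a model of $B$, then $A_K$ is a model of $B_K$. So Propositions 6.2(1) and 3.3(1) give the following.

$(\ast)$ *If the realisation is admissible, then $A_{\bar k}$ is regular.*

**Proof of Theorem B(1).** Take $A$ from Proposition 4.1. By Proposition 6.1 it is a model of a Laurent dg category $B$. Every $F(A_K)=F(A)_K$ is flat. By Proposition 6.2(2), $\mathcal T_0=\operatorname{per}_{\rm dg}B$, with the Yoneda functor $j_0$, is an absolute realisation.

**Proof of Theorem B(2).** Take a model $A$ of the admissible realisation. By $(\ast)$ and Proposition 3.3(2), $F(A)$ is flat. So the sequence (2) verifies (P).

**Proof of Theorem B(3).** Keep $A$ and $(\mathcal T_0,j_0)$ from the proof of B(1). Let $(\mathcal T',j')$ be an admissible realisation of $(\mathcal C',\Sigma')$, with Laurent category $B'$ and model $A'$. By $(\ast)$, $A'_{\bar k}$ is regular.

Suppose that $G$ satisfies the hypotheses of Proposition 5.2. Then it has a lift $f$ with $\varphi_f$ invertible. By (4), the composite $A\to A'\to B'$ inverts the classes $\iota$. Proposition 6.1(2) gives a quasi-functor
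$$\Phi\colon\mathcal T_0\to\mathcal T'\qquad\text{with}\qquad H_0(\Phi)j_0\cong j'G. \tag{7}$$

*Uniqueness of the realisation.* Take $(\mathcal C',\Sigma')=(\mathcal C,\Sigma)$ and let $G$ be the identity. Then $H_0\Phi$ is bijective on $\operatorname{Hom}(j_0X,j_0Y[i])$ for every $i$. Indeed, source and target vanish if $i\notin d\mathbb Z$, and $j_0Y[nd]\cong j_0\Sigma^nY$. Since $\mathcal C$ generates both sides, $\Phi$ is invertible. So every admissible realisation is equivalent to $(\mathcal T_0,j_0)$.

*Uniqueness of $\Sigma$.* Case (b) of Proposition 5.2 gives an isomorphism $\Sigma^{-1}\cong\Sigma'^{-1}$.

*Functors.* By uniqueness we may assume that $(\mathcal T,j)=(\mathcal T_0,j_0)$. The category $\mathcal C$ has weak kernels by Lemma 2.2. If $X\to Y$ is a weak kernel of $g\colon Y\to W$, then
$$\mathcal C(-,X)\to\mathcal C(-,Y)\to\mathcal C(-,W)$$
begins a projective resolution of $\operatorname{coker}\mathcal C(-,g)$. So a left module $N$ is flat exactly when all the sequences $N(X)\to N(Y)\to N(W)$ are exact. Hence $G$ preserves weak kernels exactly when every $\mathcal C'(Z,G-)$ is flat. Sufficiency now follows from (7).

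For necessity, let $G$ be the restriction of an exact functor $H_0\mathcal T\to H_0\mathcal T'$. Clearly $G\Sigma\cong\Sigma'G$. Given $g\colon Y\to W$ in $\mathcal C$, let $Z$ be its fibre in $H_0\mathcal T$. Choose a triangle $X\to Z\to Z''\to X[1]$ with $X\in\mathcal C$ and $Z''\in\mathcal C[1]*\cdots*\mathcal C[d-1]$; for $d=1$ this means $Z''=0$. Then $X\to Z\to Y$ is a weak kernel of $g$. This description is preserved by the exact functor, so $G$ preserves this weak kernel. Any two weak kernels of $g$ factor through each other, so $G$ preserves all of them. ∎

**Proof of Corollary C.** For (1), two enhancements give two realisations of $(\mathcal C,[d])$, where $\mathcal C$ is the bounded subcategory. Apply A(2).

For (2), take $d=1$. Through $G$, an enhancement of $T'$ is a realisation of $(T,G^{-1}[1]G)$. We have $G^{-1}[1]G\cong[1]$, by hypothesis or by A(3). By A(2), $G$ is isomorphic to the functor induced by an invertible quasi-functor.

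For (3), exact functors commute with the shift and preserve weak kernels. Apply A(4) with $d=1$. ∎

## 8. Sharpness

**Imperfect fields.** Let $k$ have characteristic $p$, and let $t\in k\setminus k^p$. Let $q>1$ be a power of $p$, and consider the field $K=k[x]/(x^q-t)$. Take $\mathcal C=\operatorname{mod}K$ and $\Sigma=\mathrm{id}$. We have $K\otimes_kK\cong K[z]/(z^q)$. The syzygies of the diagonal bimodule alternate between $K[z]/(z^{q-1})$ and $K$. So (P) holds exactly when $d$ is even or $q=2$.

On the other hand, let $B_0=K[\iota^{\pm1}]$, with $|\iota|=d$ and zero differential. Every graded $B_0$-module is free, so $\operatorname{per}_{\rm dg}B_0$ is always a realisation. For $d=1$ and $q=p^2$, this shows that A(1) fails over $k$.

Now take $d=2$. The realisation $\operatorname{per}_{\rm dg}B_0$ is not absolute. Indeed, $\tau_{\geq0}(B_0)_{\bar k}$ has $\bar k[z]/(z^q)$ as an augmented retract. So $\operatorname{Tor}_i(\bar k,\bar k)\neq0$ over it for every $i\geq0$, and Proposition 6.2(1) applies.

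Theorem B provides an absolute realisation $(\mathcal T,j)$. The graded endomorphism algebra of $jK$ is again $K[\iota^{\pm1}]$. Hence both $H_0\mathcal T$ and $\operatorname{per}B_0$ are the category of finitely generated graded $K[\iota^{\pm1}]$-modules, with split triangles. A quasi-equivalence $\mathcal T\simeq\operatorname{per}_{\rm dg}B_0$ would send $jK$ to a shift of $B_0$, and would make the formal realisation absolute.

So over every imperfect field there is a triangulated category with two indecomposables and two inequivalent enhancements. In particular A(2) fails for $d=1$.

**Boundedness cannot be dropped from A(1).** Let $k$ be algebraically closed, let $d=1$, and let $\mathcal C$ be the bounded derived category of the Kronecker quiver, with $\Sigma=[1]$. If (P) held, its usual enhancement would be absolute, by Theorem B. Every Kronecker representation over $k(t)$ would then be a summand of an object defined over $k$. This is false for the representation of dimension $(1,1)$ with maps $1$ and $t$.

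**Limits of the statements.** In Corollary C(3), the isomorphism cannot always be chosen compatible with the given commutation isomorphism for the shift. Canonaco and Ornaghi [CO] construct an exact functor from $D^b(kA_3)$ to a Hom-finite derived category that has no lift in this stronger sense. Also, as in [Mu], we do not claim that every triangulation of $(\mathcal C,\Sigma)$ is algebraic. That fails already for finite categories [DM, HL].

## References

[Am] C. Amiot, *Cluster categories for algebras of global dimension 2 and quivers with potential*, Ann. Inst. Fourier 59 (2009).

[AR] M. Auslander, I. Reiten, *On a theorem of E. Green on the dual of the transpose*, CMS Conf. Proc. 11 (1991).

[BDG] D. Blanc, W. Dwyer, P. Goerss, *The realization space of a Π-algebra: a moduli problem in algebraic topology*, Topology 43 (2004).

[BPP] N. Broomhead, D. Pauksztello, D. Ploog, *Discrete triangulated categories*, arXiv:1512.01482.

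[CNS] A. Canonaco, A. Neeman, P. Stellari, *Uniqueness of enhancements for derived and geometric categories*, arXiv:2101.04404.

[CO] A. Canonaco, M. Ornaghi, *New examples of non-Fourier-Mukai exact functors via non-isomorphic octahedra*, arXiv:2601.21559.

[Co] R. Colby, *Rings which have flat injective modules*, J. Algebra 35 (1975).

[CQ] J. Cuntz, D. Quillen, *Algebra extensions and nonsingularity*, J. Amer. Math. Soc. 8 (1995).

[DM] J. Díaz Cabrera, F. Muro, *An exotic finite pretriangulated category over any algebraically closed field*, arXiv:2608.15203.

[Dr] V. Drinfeld, *DG quotients of DG categories*, J. Algebra 272 (2004).

[Gu] L. Guo, *Cluster tilting objects in generalized higher cluster categories*, J. Pure Appl. Algebra 215 (2011).

[Ha] N. Hanihara, *Truncation of dg categories and connective resolutions*, arXiv:2610.08218.

[HL] P. He, B. Le, *From pre-triangulation to triangulation: obstructions and exact lifting*, arXiv:2609.08684.

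[IT] K. Igusa, G. Todorov, *Cluster categories coming from cyclic posets*, Comm. Algebra 43 (2015).

[IY] O. Iyama, Y. Yoshino, *Mutation in triangulated categories and rigid Cohen–Macaulay modules*, Invent. Math. 172 (2008).

[JM] G. Jasso, F. Muro, *The derived Auslander–Iyama correspondence*, with an appendix by B. Keller, J. Amer. Math. Soc., doi:10.1090/jams/1079; arXiv:2208.14413.

[Ke] B. Keller, *On differential graded categories*, Proc. ICM 2006, vol. II.

[LO] V. Lunts, D. Orlov, *Uniqueness of enhancement for triangulated categories*, J. Amer. Math. Soc. 23 (2010).

[Mu] F. Muro, *Enhanced finite triangulated categories*, J. Inst. Math. Jussieu 21 (2022); arXiv:1810.10068.

[Ne] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).

[PY] C. Paquette, E. Yıldırım, *Completions of discrete cluster categories of type 𝔸*, arXiv:2006.07285.

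[To] R. Tomonaga, *Auslander correspondence for higher stable dg categories and cluster Morita theory*, arXiv:2608.30740.
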